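\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\mathfrak e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Singular strata and volume growth]{On the singular strata of the
Ricci flow and the volume growth of shrinking solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove packing and volume estimates with the optimal exponent for all
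quantitative strata in a time slice of a Ricci flow, in every dimension
and with no curvature assumption. We also show that the strata at a
singular time are rectifiable. As an application, a complete shrinking
soliton whose scalar curvature has lower limit greater than $(k-1)/2$ at
infinity has volume growth of order at most $n-k$, for $2\le k\le n-1$.
\end{abstract}
\maketitle

\section{The results}

Let $(M^n,g,f)$ be a complete gradient shrinking Ricci soliton, with
$$\Ric+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f.$$
Cao and Zhou \cite{CZ} showed, with no hypothesis on the curvature, that
$2\sqrt f$ differs from the distance to a fixed point by a bounded amount,
and that balls of large radius $r$ have volume at most $Cr^n$. The cylinders
$\mathbb S^k\times\mathbb R^{n-k}$ suggest a finer law: the order of growth
should not exceed the number of Euclidean directions visible at infinity.
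This is a special case of a question about arbitrary Ricci flows. How large
is the set of points near which the flow never splits off $j+1$ lines?
We answer it for time slices, with the optimal exponent.

We write $s=-t$ for backward time, and say that a flow $g_s$ is
\emph{defined up to $S$} if it exists for $0<s\le S$. Two kinds of flows
on connected manifolds are allowed:
\begin{enumerate}
\item[(i)] flows on closed manifolds, possibly singular at $s=0$;
\item[(ii)] the flow of a complete shrinking soliton, with time translated
so that $s=0$ precedes its singular time.
\end{enumerate}
If the flow is smooth up to $s=0$, a \emph{pole} is a point $z\in M$, and
$K_z$ is the conjugate heat kernel based at $(z,0)$. In the singular case a
pole is a locally smooth limit $K_z$ of conjugate heat kernels based at
$(x_i,t_i)$ with $t_i\uparrow0$. Put
$$K_z=(4\pi s)^{-n/2}e^{-f_z},\qquad d\nu_{z,s}=K_z\,dV_{g_s},$$
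and let $\E_{z,s}$ denote the integral against $\nu_{z,s}$. Perelman's
entropy is
$$W_z(s)=\E_{z,s}\big[s(|\nabla f_z|^2+R)+f_z-n\big].$$
As in \cite{Ba1,FL1}, distances between poles are measured by heat kernels.
Let $d(z,z')$ be the infimum of those $r\le\sqrt S$ for which the
$1$-Wasserstein distance between $\nu_{z,r^2}$ and $\nu_{z',r^2}$ is at most
$r$, and let it be $\sqrt S$ if there is no such $r$. This is a metric, and
$B(z,r)$ denotes its closed balls.

For a solution $u$ of the heat equation $\partial_tu=\Delta u$, put
$\|u\|_{z,s}^2=\E_{z,s}|\nabla u|^2$. This is nondecreasing in $s$. We call
$z$ \emph{$(k,\eta)$-split at scale $s$} if there is a $k$-dimensional space
of heat solutions on $(0,s]$, modulo constants, whose nonzero elements satisfy
$$(1-\eta)\|u\|^2_{z,s}<\|u\|^2_{z,\eta s}<\infty .$$
If also $W_z(\eta s)-W_z(s)<\eta$, we call $z$ \emph{$(k,\eta)$-symmetric at
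scale $s$}. The quantitative stratum $\mathcal S^j_{\eta,r}$ consists of the
poles which are not $(j+1,\eta)$-symmetric at any scale $s\in[r^2,1]$.
Throughout, $1\le j\le n-1$.

\begin{theorem}\label{main}
Suppose the flow is defined up to $1$ and $W_z(1)\ge-Y$ for all poles $z$.
There are $c=c(n)>0$ and $C=C(n,Y,\eta)$ such that, for every pole $z_*$ and
$r\le c$, the set $\mathcal S^j_{\eta,r}\cap B(z_*,c)$ is covered by
$$Cr^{-j}$$
balls of radius $r$. If the flow is smooth up to $s=0$, the
$r$-neighborhood of this set has volume at most $Cr^{n-j}$.
\end{theorem}

Let $\mathcal S^j$ be the set of poles $z$ for which there are $\eta,s_0>0$
such that $z$ is not $(j+1,\eta)$-symmetric at any scale $s\le s_0$.

\begin{theorem}\label{rect}
For every Ricci flow on a closed manifold, $\mathcal S^j$ is a countable
union of closed sets of finite $\mathcal H^j$ measure, and it is
$j$-rectifiable. More precisely, up to an $\mathcal H^j$-null set, it is a
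countable union of sets bi-Lipschitz to subsets of $\mathbb R^j$.
\end{theorem}

\begin{remark}
By Bamler's compactness and splitting theorems \cite{Ba2,Ba3},
$\mathcal S^j$ contains every pole at which no tangent flow splits off
$\mathbb R^{j+1}$. Bamler \cite{Ba3} estimated the quantitative strata by the
method of Cheeger--Naber \cite{CN}, which loses a factor $r^{-\eps}$. The
flows on $\mathbb S^{n-j}\times\mathbb T^j$, $j\le n-2$, show that the
exponent in Theorem~\ref{main} cannot be improved. Fang--Li \cite{FL2} proved
rectifiability in space-time for cylindrical singularities and their
quotients, and for all strata in dimension four, where they also obtained
sharp volume bounds. Gianniotis \cite{Gi} studied the nondegeneration of
splitting maps under a Type I curvature bound. To our knowledge, the
theorems above were not known for general strata in higher dimensions. They
are the time-slice counterparts of the theorems of Cheeger--Jiang--Naber
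\cite{CJN} on lower Ricci bounds.
\end{remark}

For solitons we obtain the following estimate.

\begin{theorem}\label{sol}
Let $(M^n,g,f)$ be a complete noncompact gradient shrinking Ricci soliton,
and let $2\le k\le n-1$ be an integer. If
$\liminf_{x\to\infty}R(x)>(k-1)/2$, then geodesic balls satisfy
$$\Vol(B_{x_0}(r))\le Cr^{n-k}\qquad(r\ge1).$$
For $k=2$ it suffices that $\liminf_{x\to\infty}R(x)>0$.
\end{theorem}

\begin{remark}
S.~Zhang \cite{Zh} proved that $R\ge\delta$ implies growth of order at most
$n-2\delta$. Theorem~\ref{sol} rounds this exponent down to an integer.
Round cylinders and the Gaussian soliton show that both the exponents and
the thresholds are optimal. For rigidity when $R\ge(n-1)/2$, see Ou--Wu
\cite{OW}.
\end{remark}

\begin{corollary}\label{closed}
Let $g(t)$, $t<T$, be a Ricci flow on a closed $n$-manifold, and let
$2\le k\le n-1$ be an integer. Suppose that $2(T-t)R\ge\rho$ near time $T$,
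where $\rho>k-1$, or merely $\rho>0$ if $k=2$. Then
$\Vol(M,g(t))\le C(T-t)^{k/2}$ near time $T$.
\end{corollary}

\begin{remark}
We do not treat the strata in space-time. Nor do we settle the question in
\cite{CZ} of whether $R$ is bounded on every shrinking soliton. For K\"ahler
solitons, boundedness was proved by Li--Zhang \cite{LZ}.
\end{remark}

Our strategy comes from \cite{CJN}: bound the Hessian of a splitting map
linearly by the entropy drop, and sum over scales. The covering argument
follows Naber--Valtorta \cite{NV}, and the stopping time argument is in the
style of David--Semmes \cite{DS}. The main difficulty is that the entropy
of a pole gives information only against the heat kernel of that pole. Two
poles give a splitting function controlled only against the smaller of their
kernels. Proposition~\ref{sharp} recovers the missing Gaussian tail when a
pole is surrounded by others. The scales at which it is not surrounded
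satisfy a packing condition.

\section{Heat kernels and splitting}

Let $P_{s,s'}$, $s<s'$, be the heat propagator from backward time $s'$ to
$s$, and let $\Box=\partial_t-\Delta$. For a heat solution $u$, the number
$u(z):=\E_{z,s}u$ is independent of $s$. We drop subscripts when the pole and
scale are clear, and write $\|\cdot\|_p$ for the norm of $L^p(\nu_{z,s})$.

We use the following known facts. For closed flows see \cite{Pe,HN,Ba1}; they
pass to singular poles by smooth convergence. For solitons see
\cite{LW1,LW2}. Here $C$ depends only on $n$ and on the exponent $p$.
First, $|\nabla Pu|\le P|\nabla u|$, and heat solutions satisfy
\begin{gather}
\mathcal D_{s,s'}u:=P_{s,s'}|\nabla u|^2-|\nabla u|^2(s)
=2\int_s^{s'}P_{s,\sigma}|\nabla^2u|^2\,d\sigma,\label{duh}\\
\Var_{z,s}(u)=2\int_0^s\|u\|_{z,\sigma}^2\,d\sigma.\label{var}
\end{gather}
The measures $\nu_{z,s}$ satisfy the Poincar\'e and logarithmic Sobolev
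inequalities
\begin{gather*}
\Var(u)\le2s\E|\nabla u|^2,\qquad
\|u-\E u\|_p\le C\sqrt s\,\|\nabla u\|_p\quad(1\le p<\infty),\\
\E[u^2\log u^2]-\E u^2\log\E u^2\le4s\E|\nabla u|^2,
\end{gather*}
and the hypercontractive estimate
\begin{equation}\label{hyp}
\|P_{s,s'}u\|_{L^q(\nu_{z,s})}\le\|u\|_{L^p(\nu_{z,s'})}
\quad\text{if }1<p\le q,\ \ \frac{q-1}{p-1}\le\frac{s'}s.
\end{equation}
The Wasserstein distance between $\nu_{z,s}$ and $\nu_{z',s}$ is
nonincreasing in $s$. Each $\nu_{z,s}$ has a \emph{center}, a point $y$ with
$\E\exp(d_{g_s}(y,\cdot)^2/Cs)\le C$. Wang's Harnack inequality \cite{Wa}
follows from the gradient estimate. In dual form it says that the kernels
based at two points $y,y'$ of one time slice satisfy, after backward time
$\tau$,
\begin{equation}\label{har}
\int K_{y'}^qK_y^{1-q}\le\exp\Big(\frac{q(q-1)\dist(y,y')^2}{4\tau}\Big),
\qquad q\ge1.
\end{equation}
Finally, put $N_z(s)=\E f_z-n/2$ and $T_z=\Ric+\nabla^2f_z-g/2s$. Then
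\begin{equation}\label{ent}
W_z\le N_z\le0,\quad N_z(s)=\frac1s\int_0^sW_z,\quad
W_z'=-2s\E|T_z|^2,\quad \E(|\nabla f_z|^2+R)\le\frac n{2s}.
\end{equation}
If the flow is defined up to $2s$, then $R\ge-n/2s$ on $(0,s]$, so
$\E_{z,s}|\nabla f_z|^2\le n/s$. On a soliton $R\ge0$ \cite{Ch}. In both cases
$W_z(s)$ is bounded below uniformly in $z$ and $s$.

On a soliton, the integrations by parts below are justified by the cutoffs
$\chi(F/A)$ of \cite{LW1}, where $F$ is the exhaustion function of
Section~\ref{growth}. Their gradients and their images under $\Box$ tend to
zero uniformly on compact time intervals as $A\to\infty$.

If $\omega$ is the minimum of finitely many kernels $K_z$, the reproduction
formula gives
\begin{equation}\label{min}
\int(P_{s,s'}\phi)\,\omega(s)\le\int\phi\,\omega(s')\qquad(\phi\ge0).
\end{equation}

\begin{lemma}\label{ratio}
There is $C=C(n)$ such that if $d(z,z')\le r$ and $s\ge Cr^2$, then
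$\ell=\log(K_{z'}/K_z)$ satisfies, with respect to $\nu_{z,s}$,
$$\|e^{\pm\ell}\|_4\le C,\qquad
\|\ell\|_4+\|e^\ell-1\|_2\le\frac{Cr}{\sqrt s},\qquad
\|e^\ell-1-\ell\|_2\le\frac{Cr^2}s.$$
\end{lemma}

\begin{proof}
At scale $4r^2$ the centers of the two measures are within distance $Cr$.
Hence $\exp(\dist(y,y')^2/Cr^2)$ has bounded integral against their product.
Use the reproduction formula, the joint convexity of
$(a,b)\mapsto a^qb^{1-q}$, and \eqref{har}. This gives $\E e^{q\ell}\le C$
for $1\le q\le c\sqrt s/r$. Exchanging $z$ and $z'$ gives the same for
negative $q$ of comparable size. These exponential moments imply the claims.
\end{proof}

The next lemma is a form of estimates in \cite{Ba1}.

\begin{lemma}\label{doub}
Suppose the flow is defined up to $C(n)r^2$. A set of poles of diameter at
most $r$ is covered by $C(n,A)$ sets of diameter at most $r/A$. If the flow
is smooth up to $s=0$, then $\Vol B(z,r)\le C(n)r^n$.
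\end{lemma}

\begin{proof}
Take $m$ poles in the set, at mutual distances greater than $\rho=r/2A$. Let
$v$ be the mean of their kernels $K_i$, and let $I(s)$ be the mean of
$\int K_i\log(K_i/v)$. At $s=c\rho^2$ the centers are $\rho/2$ apart, so the
measures give mass at least $1/2$ to disjoint sets. Fano's inequality gives
$I\ge\frac12\log m-\log2$ there. At $s=Cr^2$ we have $I\le C$, by
Lemma~\ref{ratio}. In between, $-I'$ is at most the mean of
$\E|\nabla f_i|^2$, hence at most $n/s$. This bounds $m$.

For a compact $\Omega\subset B(z,r)$ of positive volume, let $v$ be the
average of $K_x$ over $x\in\Omega$, at $s=Cr^2$. The lower bound on $R$ gives
$v\le C/\Vol\Omega$. By \eqref{ent} and Lemma~\ref{ratio},
$\E_{x,s}f_z\le C$. Hence
$$\log\Vol\Omega-C\le-\int v\log v\le-\int v\log K_z\le\frac n2\log s+C.
\qedhere$$
\end{proof}

Decreasing $\eta$ enlarges the strata, so from now on $\eta\le1/4$. Define
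the nonnegative quadratic form
$\Lambda_{z,s}(u)=\|u\|^2_{z,s}-\|u\|^2_{z,\eta s}$ and the \emph{defect}
$$\df(z,s)=\inf_{\dim F=j}\ \sup_{0\ne u\in F}
\Big(1-\frac{\|u\|^2_{z,\eta^2s}}{\|u\|^2_{z,s}}\Big).$$

\begin{lemma}\label{gap}
{\rm(a)} Suppose $z$ is not $(j+1,\eta)$-split at scale $s$, and
$\Lambda\le\eps\|\cdot\|^2$ on a $j$-dimensional space $F$, where
$\eps<\eta/2$. Then $\Lambda(q)\ge\frac\eta2\|q\|^2$ for $q\perp F$, and for
every $u$,
$$\dist(u,F)\le C(\eta)\big(\sqrt{\Lambda(u)}+\sqrt\eps\,\|u\|\big).$$

{\rm(b)} Suppose that, for $0\le i\le k$, the pole $z$ is not
$(j+1,\eta)$-split at scale $\eta^i$ and $\df(z,\eta^i)<\eta/2$. If
$\|u\|_{z,1}\le1$, then
$$\|u\|^2_{z,1}-\|u\|^2_{z,\eta^{k+1}}\le
C(\eta)\Big(\Lambda_{z,1}(u)+\sum_{i\le k}\df(z,\eta^i)\Big).$$
\end{lemma}

\begin{proof}
If $q\perp F$ violated the first inequality, we would have
$\Lambda<\eta\|\cdot\|^2$ on the nonzero elements of $F\oplus\mathbb Rq$. The
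second inequality is then the triangle inequality for $\sqrt\Lambda$.

For (b), take spaces $F_i$ with defect $\eps_i$ arbitrarily close to
$\df(z,\eta^i)$. Let $b_i=\dist(u,F_i)$ at scale $\eta^i$. Write $u=p+q$ with
$p\in F_i$ and $q\perp F_i$. At the next scale $\Lambda(p)\le\eps_i$ and
$\|q\|^2\le(1-\eta/2)b_i^2$. So (a) gives
$$b_{i+1}\le(1-\eta/4)b_i+C(\sqrt{\eps_i}+\sqrt{\eps_{i+1}}).$$
Thus $\sum b_i^2\le C(b_0^2+\sum\eps_i)$. Now use
$\Lambda_{z,\eta^i}(u)\le2\eps_i+2b_i^2$, and bound $b_0$ by (a).
\end{proof}

\section{Splitting functions and the entropy drop}

In this section the flow is defined up to $800$. We fix a small constant
$\lambda=\lambda(n,\eta)$, which will be decreased finitely many times.
Constants $C$ depend on $n$, $\eta$ and the indicated parameters, but not on
$\lambda$. For $0<\theta\le\eta^2$ put
$$p_\theta(z)=W_z(\theta)-W_z(400).$$
The constants do not depend on $\theta$.

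As in \cite{FL2}, we replace $sf_z$ by a heat solution. Define
$$H_z(s)=\frac1{200}\int_{200}^{400}P_{s,s'}\big(s'(f_z-\E f_z)\big)\,ds',
\qquad v_z=H_z-s(f_z-\E f_z).$$
Thus $H_z(z)=0$. By \eqref{hyp}, $\nabla H_z$ is bounded in
$L^8(\nu_{z,20})$. Lemma~\ref{ratio} then gives
\begin{equation}\label{L4}
\|\nabla H_z\|_{L^4(\nu_{y,s})}\le C\qquad
\text{if }d(y,z)\le2\lambda,\ s\le20.
\end{equation}

\begin{lemma}\label{one}
For $\theta\le s\le200$,
$$\E_{z,s}\big(v_z^2+|\nabla v_z|^2\big)
+\int_\theta^{200}\E_{z,\sigma}|\nabla^2v_z|^2\,d\sigma\le Cp_\theta(z).$$
\end{lemma}

\begin{proof}
Drop the index $z$ and let $w=s(2\Delta f-|\nabla f|^2+R)+f-n$. The conjugate
heat equation and the Bianchi identity give
$$\Box(sf)=-w-\frac n2,\qquad \nabla w=2s\big(\dv T-T(\nabla f)\big).$$
For $v=P_{s,s'}(s'f)-sf$, Bochner's formula and integration by parts give
$$-\frac d{ds}\E|\nabla v|^2=-2\E|\nabla^2v|^2-4s\E\langle T,\nabla^2v\rangle
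\le-\E|\nabla^2v|^2+4s^2\E|T|^2.$$
Integrate from $s'$, where $v=0$, use \eqref{ent}, and average over $s'$.
The bound on $v_z^2$ is the Poincar\'e inequality.
\end{proof}

For two poles put $h=H_z-H_{z'}$, $\ell=\log(K_{z'}/K_z)$ and
$\omega=\min(K_z,K_{z'})$. Since $\nabla^2\ell=T_z-T_{z'}$, Lemma~\ref{one}
gives, for $\theta\le s\le200$,
\begin{equation}\label{pair}
\int|\nabla h-s\nabla\ell|^2\omega(s)
+\int_\theta^{200}\!\!\int|\nabla^2h|^2\omega
\le C\big(p_\theta(z)+p_\theta(z')\big).
\end{equation}

In the rest of the section $z_1,\dots,z_m\in B(z,\lambda)$, and
$$h_i=H_z-H_{z_i},\qquad
\eps=p_\theta(z)+\sum_ip_\theta(z_i),\qquad \|\cdot\|=\|\cdot\|_{z,1}.$$

\begin{lemma}\label{const}
Let $h=\sum c_ih_i$ with $|c|\le1$. For $\eta^2\le s\le1$, with respect to
$\nu_{z,s}$,
$$\big\|(|\nabla h|-\|h\|)_+\big\|_4+\big\||\nabla h|-\|h\|\big\|_1
\le C(m)\sqrt\eps.$$
In particular $\|h\|^2-\|h\|^2_{z,\eta^2}\le C(m)\sqrt\eps\,\|h\|$.
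\end{lemma}

\begin{proof}
Let $\omega$ be the minimum of all $m+1$ kernels. By Lemma~\ref{ratio},
$\E(K_z/\omega)^2\le C$ for $\eta^2\le s\le20$. By \eqref{pair} and
H\"older's inequality, there is $s'\in[10,20]$ at which
$\|\nabla^2h\|_{4/3}\le C\sqrt\eps$. Put $a=\E_{z,s'}|\nabla h|$ and
$Q=P_{s,s'}|\nabla h|$. The Poincar\'e inequality and \eqref{hyp} give
$\|Q-a\|_4\le C\sqrt\eps$. Moreover
$0\le Q-|\nabla h|\le(\mathcal D_{s,s'}h)^{1/2}$. By \eqref{duh}, \eqref{min}
and \eqref{pair},
$$\E(\mathcal D_{s,s'}h)^{1/2}\le
\Big(\int\omega\,\mathcal D_{s,s'}h\Big)^{1/2}
\big(\E(K_z/\omega)\big)^{1/2}\le C\sqrt\eps.$$
This proves the estimate with $a$ in place of $\|h\|$. Taking $s=1$ shows
that $|a-\|h\||\le C\sqrt\eps$.
\end{proof}

\begin{lemma}\label{dist}
Let $m=2$ and $\eps\le1$, and put $r=d(z,z_1)$.

{\rm(a)} We have $\|h_1\|\le C(r+\eps^{1/4})$, and every heat solution $u$
satisfies
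$$\big|u(z_1)-u(z)-\Cov_{z,1}(u,h_1)\big|\le C(r^2+\eps^{1/4})\|u\|.$$

{\rm(b)} If $\theta\le c(n)d(z_1,z_2)^2$, then
$d(z_1,z_2)\le C(\|h_1-h_2\|+\sqrt\eps)$.
\end{lemma}

\begin{proof}
(a) Work at $s=1$ with $\ell=\log(K_{z_1}/K_z)$. By \eqref{pair} and the
H\"older and Poincar\'e inequalities, $h_1-\ell$ is within $C\sqrt\eps$ of
its mean in $L^{4/3}$. By \eqref{L4} it is within $C$ of its mean in $L^4$.
Interpolation and Lemma~\ref{ratio} give
$$\|e^\ell-1-(h_1-\E h_1)\|_2\le C(r^2+\eps^{1/4}).$$
The second claim follows because $u(z_1)-u(z)=\E[(u-\E u)(e^\ell-1)]$. We
also get $\Var(h_1)\le C(r+\eps^{1/4})^2$. This gives the first claim, by
\eqref{var} and Lemma~\ref{const}.

(b) Write $\rho=d(z_1,z_2)$ and $K_i=K_{z_i}$. The integral
$\int K_1K_2/(K_1+K_2)$ is less than $1/4$ at $s=c\rho^2$, since the centers
are then $\rho/2$ apart. It exceeds $1/4$ at $s=C\rho^2\le1$, by
Lemma~\ref{ratio}. Choose an intermediate $s$ where it equals $1/4$.
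The function $b=K_2/(K_1+K_2)$ then has means $1/4$ and $3/4$ for the two
measures, and $\int b^2(K_1+K_2)=3/4$. So its two variances add up to $1/8$.
With $\ell=\log(K_2/K_1)$ and $\omega=\min(K_1,K_2)$, the Poincar\'e
inequality yields $\int|s\nabla\ell|^2\omega\ge s/4$. By \eqref{pair},
\eqref{min} and Lemmas~\ref{ratio} and~\ref{const},
$$\frac s4\le2\,\E_{z_1,1}|\nabla(h_1-h_2)|^2+C\eps
\le C\big(\|h_1-h_2\|^2+\eps\big).\qedhere$$
\end{proof}

Call a $j$-tuple $(h_i)_{i\in I}$ \emph{$\beta$-independent} if
$\|\sum_Ic_ih_i\|\ge\beta|c|$ for all $c$.

\begin{lemma}\label{span}
There is $C_1(n,\eta)\ge1$ such that for each $\beta\in(0,1)$ there are
$\delta,\beta'>0$ with the following property. Let $z\in X\subset
B(z,\lambda)$, and suppose $p_\delta\le\delta$ on $X$. Then either $X$ is
covered by $C_1\beta^{1-j}$ sets of diameter at most $\beta\lambda$, or there
are $z_1,\dots,z_j\in X$ for which $h_1,\dots,h_j$ are $\beta'$-independent.
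\end{lemma}

\begin{proof}
Take a maximal $\beta\lambda/2$-separated subset of $X$. For small $\delta$,
Lemma~\ref{dist} shows that the corresponding functions $h$ have norm at most
$C\lambda$ and are $c\beta\lambda$-separated. If they all lie within
$c\beta\lambda/4$ of a $(j-1)$-dimensional subspace, there are at most
$C_1\beta^{1-j}$ of them. Otherwise choose $j$ of them successively, each at
least this far from the span of its predecessors.
\end{proof}

Lemma~\ref{const} bounds the defect by $C\sqrt\eps$, which need not be
summable over scales. We now improve this to $C\eps$.

\begin{proposition}\label{sharp}
Take $\theta=\eta^2$, and suppose $z$ is not $(j+1,\eta)$-split at scale $1$.
Let $h_1,\dots,h_j$ be $\beta$-independent, with span $F$. Suppose that for
every $\phi\in F$ there is a $\beta$-independent $j$-tuple $(h_i)_{i\in I}$
with $\langle h_i,\phi\rangle\ge0$ for all $i\in I$. Then
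$$\df(z,1)\le C(m,\beta)\,\eps.$$
\end{proposition}

\begin{proof}
We may assume $\eps$ is small. Put $s=\eta^2$ and $\nu=\nu_{z,s}$.

\emph{Step 1: linear relations.} Let $I$ be a $\beta$-independent tuple, and
let $h$ be a combination of $h_1,\dots,h_m$ with bounded coefficients. Write
$h=\sum_Ic_ih_i+q$, with $q$ orthogonal to the tuple. Lemmas~\ref{gap}(a)
and~\ref{const} give
$\frac\eta2\|q\|^2\le\Lambda_{z,1}(q)\le C\sqrt\eps\|q\|$. Hence
\begin{equation}\label{rel}
\|q\|\le C\sqrt\eps.
\end{equation}
By \eqref{duh}, $\int_s^1\E|\nabla^2q|^2\le C\eps$. Let $\omega_I$ be the
minimum of $K_z$ and the $K_{z_i}$, $i\in I$. Applying \eqref{pair} to each
$h_i$, $i\in I$, and then \eqref{duh} and \eqref{min}, we obtain
\begin{equation}\label{DI}
\int\omega_I\,\mathcal D_{s,1}h\le C\eps.
\end{equation}

\emph{Step 2: a kernel is large on its own side.} At scale $s$ put
$$\psi_i=\frac{h_i-\E h_i}s,\qquad \ell_i=\log\frac{K_{z_i}}{K_z},\qquad
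\zeta=\ell_i-\psi_i.$$
We claim that
\begin{equation}\label{side}
\nu\{\psi_i\ge-1,\ \ell_i\le-3\}\le C\eps.
\end{equation}
Let $\chi=\min(1,e^{\psi_i/2})$ and $\xi=\chi\min(1,(-\zeta-1)_+)$. For small
$\lambda$ and $\eps$, Lemmas~\ref{ratio} and~\ref{dist}(a) give
$\nu\{\zeta<-1\}\le1/2$ and $\|h_i\|^2\le s/8$. Thus
$\E\xi^2\le2\Var\xi\le4s\E|\nabla\xi|^2$. Now
$$|\nabla\xi|^2\le2\chi^2|\nabla\zeta|^2\,1_{\{\zeta>-2\}}
+\tfrac12\xi^2|\nabla\psi_i|^2.$$
On $\{\zeta>-2\}$ we have $\chi^2K_z\le e^2\min(K_z,K_{z_i})$. So the first
term has integral at most $C\eps$, by \eqref{pair}. Estimating the second by
Lemma~\ref{const}, we get
$$\E\xi^2\le C\eps+\frac{4\|h_i\|^2}s\E\xi^2\le C\eps+\tfrac12\E\xi^2.$$
Since $\xi^2\ge e^{-1}$ on the set in \eqref{side}, the claim follows.

\emph{Step 3: conclusion.} For $y\in M$, the functional
$u\mapsto u(y,s)-\E u$ on $F$ is the inner product with some $\phi_y\in F$.
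By \eqref{rel} and the Poincar\'e and Chebyshev inequalities,
$$|\psi_i(y)-\langle h_i,\phi_y\rangle/s|\le1\quad\text{for all }i$$
outside a set of $\nu$-measure at most $C\eps$. Apply the hypothesis to
$\phi_y$, and then \eqref{side}. Outside a set $\Omega$ with
$\nu(\Omega)\le C\eps$, we find $K_z\le e^3\max_I\omega_I$, where $I$ ranges
over the $\beta$-independent tuples.

Let $h\in F$ with $\|h\|=1$. Then
$\mathcal D_{s,1}h\le2+2P_{s,1}(|\nabla h|-1)_+^2$. By \eqref{DI} and
Lemma~\ref{const},
$$1-\|h\|_{z,s}^2=\E\,\mathcal D_{s,1}h
\le e^3\sum_I\int\omega_I\mathcal D_{s,1}h+2\nu(\Omega)+C\eps\le C\eps.
\qedhere$$
\end{proof}

\section{Dimension reduction}

We next show that a pole of the stratum has no more entropy, up to a small
error, than nearby almost self-similar poles which span $j$ directions.

\begin{proposition}\label{red}
Given $n,\eta,Y,\beta$ and $\tau\in(0,1)$, there is $\delta>0$ with the
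following property. Let the flow be defined up to $1/\delta$, and let
$z_0,\dots,z_j,y\in B(z_0,\lambda)$ satisfy $W(1/\delta)\ge-Y$. Suppose that
\begin{enumerate}
\item $W_{z_i}(\delta)-W_{z_i}(1/\delta)\le\delta$ for $0\le i\le j$;
\item the functions $h_i=H_{z_0}-H_{z_i}$, $1\le i\le j$, are
$\beta$-independent;
\item $y$ is not $(j+1,\eta)$-symmetric at any scale in $[\delta,1]$.
\end{enumerate}
Then $W_y(\tau)\le W_{z_0}(\delta)+\tau$.
\end{proposition}

\begin{proof}
Consider a sequence of counterexamples with $\delta\to0$. The symbol $o(1)$
refers to this sequence, with all other parameters fixed. Constants in
$O(\cdot)$ do not depend on the scale.

\emph{Step 1: passing from $z_i$ to $y$.} Let $z$ be one of the $z_i$, and put
$\ell=\log(K_y/K_z)$. For smooth $G$ with compactly supported derivative, the
conjugate heat equation gives
\begin{equation}\label{G}
\frac d{ds}\E_{y,s}G(\ell)=-\E_{y,s}\big[(G'+G'')(\ell)|\nabla\ell|^2\big].
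\end{equation}
Here $\nabla\ell=(\nabla H_z-\nabla v_z)/s-\nabla f_y$. On $\{\ell\le2A\}$ we
have $K_y\le e^{2A}K_z$, so $\nabla v_z\to0$ in $L^2(\nu_{y,s})$ on this set,
by Lemma~\ref{one}.

Take $G(\ell)=\chi(\ell/A)$, where $A\ge1$ and $\chi$ rises from $0$ to $1$ on
$[1,2]$. Integrate \eqref{G} from $s$ to $1$, using \eqref{L4} and, at scale
$1$, Lemma~\ref{ratio}. We get
\begin{equation}\label{ac}
\nu_{y,s}\{\ell>2A\}\le C(s)/A+o(1).
\end{equation}
Hence convergence in $\nu_{z,s}$-measure implies convergence in
$\nu_{y,s}$-measure, locally uniformly in $s\in(0,1]$. In particular
$\ell-\tilde\ell\to0$ in $\nu_{y,s}$-measure, where
\begin{equation}\label{tl}
\tilde\ell=\frac{H_z}s+\E_{z,s}f_z-f_y,\qquad
\E_{y,s}\tilde\ell=\frac{H_z(y)}s+N_z(s)-N_y(s).
\end{equation}
By the Poincar\'e inequality and Lemma~\ref{ratio}, $H_z(y)$ is bounded, and
$\tilde\ell$ is bounded in $L^2(\nu_{y,s})$ for fixed $s$.

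\emph{Step 2: the norm of $H_z$ at $y$.} Now choose $G(\ell)=\ell$ on
$[-A,A]$, with $0\le G'\le1$, $|G''|\le C/A$, and $G'$ supported in
$[-2A,2A]$. Integrate \eqref{G} over $[s,2s]$. Pass to the limit along the
sequence, and then let $A\to\infty$. The functions $|\nabla H_z|^2$ are
uniformly integrable by \eqref{L4}. The terms containing $\nabla f_y$
contribute $O(s^{-1/2})$, and $|N_z|,|N_y|\le Y$. Thus
$$\frac{H_z(y)}{2s}=\int_s^{2s}\|H_z\|^2_{y,\sigma}\frac{d\sigma}{\sigma^2}
+O(s^{-1/2})+o(1).$$
Since $\|H_z\|_{y,\sigma}$ is monotone, for $\sigma\le1/2$ we obtain
\begin{equation}\label{norm}
\|H_z\|^2_{y,\sigma}=H_z(y)+O(\sqrt\sigma)+o(1).
\end{equation}

Write $H=H_{z_0}$ and $\|\cdot\|=\|\cdot\|_{z_0,1}$, and let $h$ be a
combination of the $h_i$ with bounded coefficients. By \eqref{pair},
\eqref{min} and \eqref{ac}, $\mathcal D_{\sigma,1}h\to0$ in
$\nu_{y,\sigma}$-measure. By Lemma~\ref{const}, $|\nabla h|-\|h\|\to0$ in
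$\nu_{y,1}$-measure. Together with \eqref{L4}, this gives
$\|h\|_{y,\sigma}=\|h\|+o(1)$. Polarizing \eqref{norm}, we get
$$2\langle H,h_i\rangle_{y,\sigma}=h_i(y)+\|h_i\|^2+O(\sqrt\sigma)+o(1).$$
Hypothesis (3) has not been used yet, so this also holds with $z_0$ in place
of $y$. There $H(z_0)=0$, and the left side is $O(\sigma^{1/4})+o(1)$ by
\eqref{norm}. Subtracting, we conclude that for bounded $a\in\mathbb R$,
\begin{equation}\label{Q}
\begin{gathered}
\|aH-h\|^2_{y,\sigma}=Q(a,h)+O(\sigma^{1/4})+o(1),\\
Q(a,h):=a^2H(y)-a\big(h(y)-h(z_0)\big)+\|h\|^2.
\end{gathered}
\end{equation}
The form $Q$ does not depend on $\sigma$.

\emph{Step 3: $Q$ bounds the entropy difference.} We claim that
\begin{equation}\label{gibbs}
\tau\big(N_y(\tau)-N_{z_0}(\tau)\big)\le Q(1,h)+o(1).
\end{equation}
Work at scale $\tau$, with $z=z_0$ in \eqref{tl}. Let $\psi$ be the truncation
of $h-h(z_0)$ to $[-A,A]$. By Lemma~\ref{const} and the gradient estimate,
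$(|\nabla h|-\|h\|)_+\to0$ in $L^2(\nu_{z_0,\tau})$. Apply the logarithmic
Sobolev inequality to $e^{a\psi/2}$ and integrate in $a\in(0,1/\tau]$, as in
Herbst's argument. This gives
$$\log\E_{y,\tau}e^{\psi/\tau-\ell}=\log\E_{z_0,\tau}e^{\psi/\tau}
\le\frac{\|h\|^2}\tau+\frac{C(\tau)}A+o(1).$$
Truncate $\psi/\tau-\ell$ to $[-B,B]$, which increases its exponential by at
most $e^{-B}$, and apply Jensen's inequality. Inside the truncation we may
replace $\ell$ by $\tilde\ell$, with error $o(1)$. Let $B\to\infty$ and then
$A\to\infty$, using the $L^2$ bounds. By \eqref{tl}, the result is
\eqref{gibbs}.

\emph{Step 4: conclusion.} By \eqref{ent}, $N_y(\tau)\ge W_y(\tau)$ and
$N_{z_0}(\tau)\le W_{z_0}(\delta)+o(1)$. So for our counterexamples,
\eqref{gibbs} gives $Q(1,h)\ge\tau^2-o(1)$. The coefficients of $Q$ are
bounded and the $h_i$ are $\beta$-independent, so the minimizing $h$ has
bounded coefficients. Hence $Q$ is uniformly positive definite.

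By \eqref{Q}, there is $\sigma_0>0$ such that, for each fixed
$\sigma\le\sigma_0$, the pole $y$ is eventually $(j+1,\eta)$-split at scale
$\sigma$. Among the scales $\sigma=\sigma_0\eta^l$, $0\le l\le Y/\eta+1$, one
satisfies $W_y(\eta\sigma)-W_y(\sigma)<\eta$. This contradicts (3).
\end{proof}

\section{Packing estimates and rectifiability}

In the next proposition either $X$ is finite or $M$ is closed. In the latter
case the poles form a compact metric space, on which $W_z(s)$ and
$\|u\|_{z,s}$ are continuous and $\df(z,s)$ is upper semicontinuous. So all
sets below are Borel. We interpret $W_z(0)$ as a limit.

\begin{proposition}\label{bilip}
There are $\delta>0$ and $L\ge1$, depending only on $n$ and $\eta$, with the
following property. Let the flow be defined up to $1/\delta$. Let $\mu$ be a
finite measure on a Borel set $X$ of poles, of diameter at most $\lambda$, and
let $r:X\to[0,\lambda]$ be $1$-Lipschitz. Assume that
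$\mu(X)\ge4^{-n}\lambda^j$, and that every $z\in X$ satisfies
\begin{enumerate}
\item $W_z(\delta r(z)^2)-W_z(1/\delta)\le\delta$;
\item $z$ is not $(j+1,\eta)$-split at any scale in $[r(z)^2,1]$;
\item $\mu(B(z,\rho))\le\rho^j$ for all $\rho\ge\delta r(z)$.
\end{enumerate}
Then there are $U:X\to\mathbb R^j$ and $X'\subset X$, with
$\mu(X')\ge\mu(X)/2$, such that
\begin{equation}\label{bl}
L^{-1}d(z,z')\le|U(z)-U(z')|\le L\,d(z,z')
\end{equation}
whenever $z,z'\in X'$ and $d(z,z')\ge r(z)$.
\end{proposition}

\begin{proof}
We choose $\lambda$, then a constant $\kappa\le4^{-n}$, and finally $\delta$.
Put $\rho_k=\lambda\eta^{k/2}$ and $\df_k(z)=\df(z,\eta^k)$. Let $k(z)$ be
the first $k\ge0$, possibly infinite, at which one of the following holds:
$$\text{(a) }\rho_k<r(z),\qquad
\text{(b) }\mu(B(z,\rho_k))<\kappa\rho_k^j,\qquad
\text{(c) }\sum_{i<k}\df_i(z)>\lambda.$$
Let $X_k=\{z:k(z)>k\}$, so that $X_0=X$. Let $X'$ consist of the poles which
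never stop or at which (a) holds when they stop.

\emph{Step 1: the map $U$.} If $z\in X_k$, then $r\le2\rho_k$ on
$X\cap B(z,\rho_k)$. By (3) and the failure of (b), this set cannot be
covered by $C_1\beta^{1-j}$ sets of diameter $\beta\rho_k$ when
$\beta=\kappa/2C_1$. Rescaling, and applying Lemmas~\ref{span}
and~\ref{const}, we get
\begin{equation}\label{crude}
\df_k(z)\le C(\kappa,\lambda)\sqrt\delta\le\lambda\qquad(z\in X_k).
\end{equation}

Fix $z_0\in X$. Let $U=(u_1,\dots,u_j)$ be an orthonormal basis of the space
just produced at $z_0$ for $k=0$. By Lemma~\ref{const}, its unit vectors
satisfy $\|\nabla u\|_4\le2$. Lemma~\ref{ratio} then shows that, for every
$z\in X$, the Gram matrices of $U$ at scales $1$ and $\eta$ are within
$C\lambda$ of the identity. For $z\in X_k$ we have
$\sum_{i\le k}\df_i(z)\le2\lambda$. By Lemma~\ref{gap}(b), the Gram matrix
stays within $C\lambda$ of the identity at all scales in $[\eta^{k+1},1]$.

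\emph{Step 2: distances.} Let $z\in X_k$. Rescale parabolically so that
$\eta^k$ becomes $1$, and rescale $U$ as a length. By \eqref{var}, the matrix
$A=\Cov_{z,1}(U)$ has eigenvalues in $[1,3]$. For $z'\in X\cap B(z,\lambda)$,
let $a\cdot U$ be the projection of $h=H_z-H_{z'}$ on the span of $U$. For
small $\delta$, Lemmas~\ref{gap}(a), \ref{const} and~\ref{dist}(a) give
\begin{equation}\label{chart}
\|h-a\cdot U\|\le C\lambda^{3/2},\qquad
|U(z')-U(z)-Aa|\le C\lambda^{3/2}.
\end{equation}
By Lemma~\ref{dist}, $\|h\|\le C\lambda$, and $\|h\|$ is comparable to
$d(z,z')$ when $d(z,z')\ge\sqrt\eta\lambda$. Take $\lambda$ small and recall
that the sets $X_k$ decrease. In the original scale we obtain $L$,
independent of $\lambda$, such that for $z\in X_k$ and $z'\in X$:
\begin{equation}\label{alive}
\begin{gathered}
\text{\eqref{bl} holds if }d(z,z')>\rho_{k+1},\\
|U(z)-U(z')|\le L\rho_k\ \text{ if }d(z,z')\le\rho_k.
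\end{gathered}
\end{equation}
This proves the assertion about $U$. It remains to bound $\mu(X\setminus X')$.

\emph{Step 3: poles stopped by {\rm(b)}.} Select such poles $z_i$ in order of
increasing $k(z_i)$, each outside the balls $B(z_i,\rho_{k(z_i)})$ already
selected, so that these balls cover them all. By \eqref{alive}, the Euclidean
balls with centers $U(z_i)$ and radii $\rho_{k(z_i)}/2L$ are disjoint. They lie
in a ball of radius $2L\lambda$. So these poles have total mass at most
$\kappa\sum\rho_{k(z_i)}^j\le C\kappa\lambda^j$. Fix $\kappa$ so that this is
at most $\mu(X)/4$.

\emph{Step 4: surrounded poles.} Fix a finite set
$\mathcal B\subset\mathbb S^{j-1}$ such that, for each unit vector $e$, some
basis of $\mathbb R^j$ lies in $\{b\in\mathcal B:b\cdot e\ge1/2\}$. Let
$\gamma>0$ be small, depending on $\mathcal B$. Put $t=1/4L$, and choose $l$
with $L\rho_{k+l}\le\gamma t\rho_k/4$. Call $z\in X_k$ \emph{surrounded} if
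for each $b\in\mathcal B$ there is $z_b'\in X_{k+l}$ with
$$|U(z_b')-U(z)-t\rho_kb|\le\gamma t\rho_k.$$
By \eqref{alive}, $d(z,z_b')\le\rho_k/2$.

Put $q_k(y)=W_y(\eta^{k+2})-W_y(400\eta^k)$ if $r(y)\le2\rho_k$, and
$q_k(y)=0$ otherwise. By (1), $\sum_kq_k(y)\le C\delta$. Since
$z_b'\in X_{k+l}$, there is $z_b\in X\cap B(z_b',\rho_{k+l})$ with
$$q_k(z_b)\le\frac1{\kappa\rho_{k+l}^j}\int_{B(z,\rho_k)}q_k\,d\mu.$$
Rescale as in Step 2, and let $h_b,a_b$ correspond to $z_b$. For small
$\lambda$, \eqref{chart} and \eqref{alive} give
$|Aa_b-t\lambda b|\le3\gamma t\lambda$. So every basis in $\mathcal B$ gives a
$c\lambda$-independent tuple of the $h_b$. Let $F$ be the span of one of them.

A unit vector $\phi\in F$ is within $C\sqrt\lambda$ of $x\cdot U$ for some
unit vector $x\in\mathbb R^j$. Hence
$\langle h_b,\phi\rangle=Aa_b\cdot A^{-1}x+O(\lambda^{3/2})$. This is positive
for all $b$ in the basis associated with $e=A^{-1}x/|A^{-1}x|$. Therefore
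Proposition~\ref{sharp} applies, and
$$\df_k(z)\le C(\kappa,\lambda)
\Big(q_k(z)+\rho_k^{-j}\int_{B(z,\rho_k)}q_k\,d\mu\Big).$$
Integrate over the surrounded poles of $X_k$, and sum over $k$. By Fubini's
theorem and (3), the total is at most $C(\kappa,\lambda)\delta\mu(X)$.

\emph{Step 5: the other poles.} Let $Y_k$ be the set of poles of $X_k$ which
are not surrounded, and take a maximal $\rho_k$-separated subset of it. To
each point $z$ of this subset we can attach a Euclidean ball of radius
$\gamma t\rho_k/2$, which lies within $\rho_k$ of $U(z)$ and at distance at
least $\gamma t\rho_k/2$ from $U(X_{k+l})$.

Balls of the same level $k$ have bounded overlap, by \eqref{alive}. A ball
of level $k'\ge k+l$ lies within $\rho_{k+l}$ of $U(X_{k+l})$, so it misses
all balls of level $k$. Thus the whole family has bounded overlap, and it lies
in a ball of radius $2L\lambda$. With (3), this gives
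$\sum_k\mu(Y_k)\le C\lambda^j$.

Combining this with \eqref{crude} and Step 4, we obtain
$$\sum_k\int_{X_k}\df_k\,d\mu\le C(\kappa,\lambda)\sqrt\delta\,\mu(X).$$
By Markov's inequality, the poles stopped by (c) have mass at most $\mu(X)/4$
when $\delta$ is small.
\end{proof}

The constant $\lambda$ is now fixed.

\begin{lemma}\label{pack}
There are $\delta_0>0$ and $C_0\ge1$, depending only on $n$ and $\eta$, with
the following property. Let $X$ be a finite set of poles of diameter at most
$D$, in a flow defined up to $D^2/\delta_0$. Let $0<r_z\le D$, with
$d(z,z')\ge r_z+r_{z'}$ for $z\ne z'$. Suppose that each $z\in X$ satisfies
$$W_z(\delta_0r_z^2)-W_z(D^2/\delta_0)\le\delta_0$$
and is not $(j+1,\eta)$-symmetric at any scale in $[r_z^2,D^2/\delta_0]$. Then
$\sum r_z^j\le C_0D^j$.
\end{lemma}

\begin{proof}
Let $\mu_0$ give mass $r_z^j$ to each $z\in X$. Let $\Theta$ be the maximum of
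$\rho^{-j}\mu_0(B(z,\rho))$ over $z\in X$ and $r_z\le\rho\le D$. It suffices
to bound $\Theta$. We may assume $\Theta\ge\delta^{-j}$, with $\delta$ from
Proposition~\ref{bilip}.

Rescale a maximizing ball to have radius $\lambda/2$, and let $\mu$ be the
restriction of $\mu_0/\Theta$ to it. For small $\delta_0$,
Proposition~\ref{bilip} applies with $r(z)=r_z$. Indeed, (3) holds for
$\rho<r_z$ because the ball then contains only $z$. By \eqref{bl}, the open
balls with centers $U(z)$ and radii $r_z/L$, $z\in X'$, are disjoint. Hence
$$\tfrac12\Theta(\lambda/2)^j\le\sum_{z\in X'}r_z^j\le C\lambda^j.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal X$ be a finite $r$-separated subset of
$\mathcal S^j_{\eta,r}\cap B(z_*,c)$. By Lemma~\ref{doub}, both assertions
follow from $\#\mathcal X\le Cr^{-j}$.

Put $\beta=(2\cdot4^nC_0C_1)^{-1}$, and let $\delta=\delta(n,Y,\eta)<\beta$ be
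small. We may assume $r\le\delta$. For $i\ge-1$, let $\mathcal N_i$ be the
supremum of $(r/D)^j\,\#E$ over all $D\in[r,\delta]$ and all
$E\subset\mathcal X$ of diameter at most $D$ such that
$$W_z(D^2/\delta^2)\ge-i\delta\quad\text{for }z\in E.$$
These numbers are finite, and $\mathcal N_{-1}=0$. We will prove
\begin{equation}\label{ind}
\mathcal N_i\le C(\delta)(1+\mathcal N_{i-1})+\tfrac12\mathcal N_i.
\end{equation}
Iterating up to $i=\lceil Y/\delta\rceil$, and using Lemma~\ref{doub}, then
finishes the proof.

Fix such $E$ and $D$. For $\rho\in\{D,D/2,D/4,\dots\}$ put
$$E(\rho)=\{z\in E:W_z(\delta^2\rho^2)\le-(i-1)\delta\}.$$
The entropy of these poles varies by at most $\delta$ on
$[\delta^2\rho^2,D^2/\delta^2]$. Call $(z,\rho)$ \emph{full} if
$\rho\ge r/\delta$ and $E(\rho)\cap B(z,2\rho)$ cannot be covered by
$C_1(\beta/4)^{1-j}$ sets of diameter $\beta\rho$. For $z\in E$, let $r_z$ be
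the largest $\rho$ for which $(z,\rho)$ is not full. Then $r_z\ge r$.

Suppose $r_z<D$, so that $(z,2r_z)$ is full. Rescale so that $8r_z$ becomes
$\lambda$. Lemma~\ref{span} supplies poles $z_0,\dots,z_j\in E(2r_z)$ to which
Proposition~\ref{red} applies, with $y=z$ and $\tau=\delta_0\lambda^2/128$,
provided $\delta$ is small. In the original scale it gives
$W_z(\delta_0r_z^2)\le-(i-1)\delta+\tau$. Hence
$$W_z(\delta_0r_z^2)-W_z(D^2/\delta_0)\le\delta+\tau\le\delta_0.$$

If $r_z<D$ for all $z\in E$, select poles in order of decreasing $r_z$,
subject to $d(z,z')\ge r_z+r_{z'}$. The selected balls $B(z,2r_z)$ cover $E$,
and $\sum r_z^j\le C_0D^j$ by Lemma~\ref{pack}. If $r_z=D$ for some $z$, that
single ball has the same two properties.

Consider one selected ball, and write $\rho=r_z$. If $\rho<r/\delta^2$, it
contains at most $C(\delta)$ points of $E$, by Lemma~\ref{doub}. Otherwise,
divide its points outside $E(\rho)$ into $C(\delta)$ sets of diameter
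$\delta^2\rho$. Each is admissible for $\mathcal N_{i-1}$. Since $(z,\rho)$ is
not full, its points in $E(\rho)$ lie in $C_1(\beta/4)^{1-j}$ sets of diameter
$\beta\rho$. Each of these is admissible for $\mathcal N_i$. So the ball
contains at most
$$\big(C(\delta)(1+\mathcal N_{i-1})+4^nC_1\beta\,\mathcal N_i\big)(\rho/r)^j$$
points of $E$. Summing over the balls gives \eqref{ind}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rect}]
The poles which are not $(j+1,\eta)$-symmetric at any scale $s\le s_0$ form a
closed set $\Sigma$, and $\mathcal S^j$ is a countable union of such sets.
Theorem~\ref{main}, rescaled, gives $\mathcal H^j(\Sigma)<\infty$. By
exhaustion, it suffices to find a bi-Lipschitz piece of positive measure in
any Borel set $A\subset\Sigma$ of positive measure.

Normalize $\mathcal H^j$ by the $j$th power of the diameter. The upper limit
of $(2\rho)^{-j}\mathcal H^j(A\cap B(z,\rho))$ as $\rho\to0$ lies in
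$[2^{-j},1]$ for almost every $z\in A$ \cite[2.10.19]{Fe}. Also $W_z(s)$
converges as $s\to0$. Pass to a subset of positive measure on which, for all
sufficiently small $\rho$ and $s$,
$$\mathcal H^j(A\cap B(z,\rho))\le2^{j+1}\rho^j,\qquad
W_z(0)-W_z(s)\le\min(\delta,\eta/2).$$
Put $\mu=2^{-j-1}\mathcal H^j|_A$. There are arbitrarily small balls with
$\mu(B(z,\rho))\ge2^{-j-2}\rho^j$. Rescale one to have radius $\lambda/2$, and
apply Proposition~\ref{bilip} with $r\equiv0$.
\end{proof}

\section{Volume growth}\label{growth}

A lower bound on the scalar curvature limits the number of splitting
directions.

\begin{lemma}\label{scal}
Suppose $R\ge0$, and $z$ is $(m,\eta)$-symmetric at scale $s$, where
$m\le n-1$. Then for some $\sigma\in[s/2,s]$,
$$2\sigma\,\E_{z,\sigma}R\le n-m+C(n)\sqrt\eta.$$
If $m=n-1$, the right side may be replaced by $C(n)\sqrt\eta$.
\end{lemma}

\begin{proof}
Take $s=1$. Let $V:TM\to\mathbb R^m$ be the differential of an orthonormal
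basis of the splitting space. By \eqref{duh} and \eqref{ent}, there is
$\sigma\in[1/2,1]$ with $\E(|\nabla V|^2+|T_z|^2)\le C\eta$. The Poincar\'e
inequality gives $\E|VV^*-\mathrm{Id}|\le C\sqrt\eta$.

Project $V$ pointwise onto the convex set of linear contractions. This gives
vector fields $X_1,\dots,X_m$ with
$$\sum X_\alpha\otimes X_\alpha\le g,\qquad \E|\nabla X_\alpha|^2\le C\eta,
\qquad \E|X_\alpha|^2\ge1-C\sqrt\eta.$$
If $m=n-1$, these properties persist when we add
$X_n=*(X_1\wedge\dots\wedge X_{n-1})$, passing to the orientation cover if
necessary. For each of the fields, the weighted Bochner formula gives
\begin{align*}
\E\big(\dv X-\langle\nabla f_z,X\rangle\big)^2
&=\E\operatorname{tr}(\nabla X\circ\nabla X)+\frac{\E|X|^2}{2\sigma}
+\E\,T_z(X,X)\\
&\ge\frac1{2\sigma}-C\sqrt\eta.
\end{align*}
So each field contributes at least $1-C\sqrt\eta$ to
$2\sigma\E|\nabla f_z|^2$. Now use the last inequality in \eqref{ent}.
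\end{proof}

\begin{proof}[Proof of Theorem~\ref{sol}]
Let $g(t)=|t|\varphi_t^*g$, $t<0$, be the flow of the soliton, and put
$F=|t|f\circ\varphi_t$. The soliton equations give $\Box F=-n/2$ and
$|\nabla F|^2\le F$. Choose $\rho$ with $2R_g\ge\rho$ outside a compact set,
where $\rho>k-1$, or $\rho>0$ if $k=2$.

For $t$ close to $0$, consider poles $x$ at time $t$ in the set
$\Omega_t=\{1\le F(\cdot,t)\le4\}$. For $s\le1$ we have
$\E_{x,s}F=F(x,t)+ns/2$ and $\Var_{x,s}F\le Cs$. Thus $F\ge1/2$ outside a set
of $\nu_{x,s}$-measure at most $Cs$. Since $R\ge0$, for small $s$ and $|t|$ we
get
$$2s\,\E_{x,s}R\ge(1-Cs)\frac{\rho s}{s+|t|}.$$
By Lemma~\ref{scal}, there are $\eta,s_0,A>0$, independent of $t$, such that no
$x\in\Omega_t$ is $(n-k+1,\eta)$-symmetric at a scale in $[A|t|,s_0]$.

By the lower bound on $f$ in \cite{CZ}, the measures $\nu_{x,1}$,
$x\in\Omega_t$, lie at bounded Wasserstein distance from each other. So
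$\Omega_t$ has bounded diameter for $d$. By Lemma~\ref{doub}, it is covered by
boundedly many balls of radius $c\sqrt{s_0}$. Apply Theorem~\ref{main},
rescaled, with $j=n-k$. It gives $\Vol_{g(t)}\Omega_t\le C|t|^{k/2}$. With
$a=1/|t|$, this reads
$$\Vol_g\{a\le f\le4a\}\le Ca^{(n-k)/2}.$$
Sum over $a=4^i$, and use $f\le Cr^2$ on $B_{x_0}(r)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{closed}]
By Lemma~\ref{scal}, there are $\eta,s_0,A>0$ such that, for $t$ near $T$, no
pole at time $t$ is $(n-k+1,\eta)$-symmetric at a scale in $[A(T-t),s_0]$.
The probability measures on $M$ at the fixed time $T-c^2s_0/2$ form a compact
set. So the poles at time $t$ are covered by boundedly many balls of radius
$c\sqrt{s_0}$. Apply Theorem~\ref{main}, rescaled, to each ball.
\end{proof}

\begin{remark}
The scalar curvature entered the proof of Theorem~\ref{sol} only through
Lemma~\ref{scal}. The same proof gives $\Vol(B_{x_0}(r))\le Cr^j$ for any
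complete shrinking soliton on which, for some $\eta>0$, no pole at a time $t<0$
is $(j+1,\eta)$-symmetric at a scale $s\ge|t|/\eta$.
\end{remark}

\end{document}
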